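\documentclass[]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}

\title{Existence of toric nearly K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine exactly which orbit structures occur on complete toric nearly
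K\"ahler $6$-manifolds. This gives compact simply connected nearly K\"ahler
manifolds with every second Betti number, and disproves a conjecture of
Moroianu and Nagy. The proof solves a problem of Minkowski type for the toric
nearly K\"ahler equation.
\end{abstract}

\section{Introduction}

In this paper a \emph{nearly K\"ahler manifold} is a connected $6$-manifold
with an $\mathrm{SU}(3)$ structure $(\omega,\psi^\pm)$ such that
$d\omega=3\psi^+$ and $d\psi^-=-2\omega^2$. Equivalently, its Riemannian cone
carries a torsion-free $G_2$ structure \cite{Bar}. The metric satisfies
$\mathrm{Ric}=5g$, so a complete example is compact with finite fundamental
group. Very few simply connected complete examples have been found. Four are
homogeneous \cite{But}, and Foscolo and Haskins \cite{FH} constructed two more,
on $\Sp^6$ and $\Sp^3\times\Sp^3$. We know of no others in the literature.

A nearly K\"ahler manifold $M$ is \emph{toric} if a $3$-torus
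$\T=\mathfrak t/\Lambda$ acts effectively by automorphisms. Moroianu and Nagy
\cite{MN} reduced the local theory to an equation of Monge--Amp\`ere type, and
conjectured that the homogeneous $\Sp^3\times\Sp^3$ is the only compact
example. Dixon \cite{Dix} described what a complete example must look like:
$M/\T$ is a $3$-sphere, and the action is free except on finitely many
\emph{singular} orbits, at least four, whose stabilizers are circles.

Fix a volume form on $\mathfrak t$, so that the multi-moment map
$\mu:M\to\Lambda^2\mathfrak t^*$, $\mu(X,Y)=\omega(X,Y)$, takes values in
$\mathfrak t$. On a singular orbit $\mu$ spans the Lie algebra of the
stabilizer (see section \ref{secTop}). The \emph{weight} of the orbit is the
primitive vector of $\Lambda$ which is a positive multiple of $\mu$. Our main
result says which weights occur.

\begin{theorem}\label{thmMain}
Let $v_1,\dots,v_k\in\Lambda$ be primitive vectors. There is a complete toric
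nearly K\"ahler manifold with exactly $k$ singular orbits, of weights
$v_1,\dots,v_k$, if and only if the $v_i$ are distinct, span $\mathfrak t$,
and satisfy $$v_1+\dots+v_k=0.$$
\end{theorem}

In particular every $k\ge4$ occurs, and the conjecture of \cite{MN} is false.
Working out the topology gives:

\begin{cor}\label{corMain}
A closed simply connected $6$-manifold admits a toric nearly K\"ahler
structure if and only if it is diffeomorphic to
$$M_n=\#_n(\Sp^2\times\Sp^4)\ \#\ \#_{n+1}(\Sp^3\times\Sp^3)$$
for some $n\geq0$. For each $n\ge1$, $M_n$ carries infinitely many pairwise
non-homothetic nearly K\"ahler metrics.
\end{cor}

We do not prove that the weights determine the metric. That question is left
open, even for $k=4$.

The proof builds one half of $M$ and then doubles it. A half determines a
convex body in $\R^3$ and a function $m$ on $\Sp^2$, which is the obstruction
to doubling smoothly. For a closed manifold, $m$ has to be replaced by a sum
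of point masses in the directions $v_i$. In section \ref{secGlobal} we prove
a priori estimates which need only $m\ge0$. In sections \ref{secRadial} and
\ref{secDegree} a degree argument shows that, as in Minkowski's problem, every
smooth positive $m$ with centre of mass at the origin occurs. In section
\ref{secSing} we let $m$ concentrate and show that the limit is smooth.

We rely on the local theories of \cite{MN} and of Madsen and Swann \cite{MS}.
The idea of treating a higher order problem by degree theory, as a
Monge--Amp\`ere equation coupled to linear equations, comes from Trudinger and
Wang \cite{TW}. The rigidity argument in section \ref{secRadial} is modelled
on Weinberger's \cite{Wei}; see \cite{BGNT} for another overdetermined
Monge--Amp\`ere problem which characterizes ellipsoids.

\section{Local theory}\label{secLoc}

Identify $\mathfrak t$ with $\R^3$, and let $X_1,X_2,X_3$ generate the action.
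Put $x=\mu$, $\eps=\psi^-(X_1,X_2,X_3)$ and $C_{ij}=g(X_i,X_j)$. Where
$\eps\ne0$, the $x_i$ are coordinates on the orbit space. Let
$R=\sum x_i\partial_{x_i}$. By \cite{MN} there is locally a function
$\varphi(x)$ such that
$$C=\Hess\varphi,\qquad s:=\eps^2=\tfrac83(\varphi-R\varphi).$$
With $q=C(x,x)$, the \emph{toric nearly K\"ahler equation} is
\begin{equation}\label{eqStar}
\det C=N,\qquad\text{where } N:=s+q.\tag{$\star$}
\end{equation}
Writing $y=\partial_x\varphi$, we have $ds=-\frac83x\cdot dy$ and
$Rs=-\frac83q$.

\begin{theorem}[{\cite[\S5]{MN}, \cite[\S2]{Dix}}]\label{thmMN}
A solution of \eqref{eqStar} with $s>0$ and $C>0$ on a contractible domain
$\Omega$ arises in this way from a toric nearly K\"ahler structure on
$\Omega\times\T$.
\end{theorem}

Let $A=\adj C-x\otimes x$, so that $ACx=sx$ and $\dv A=-4x$. Let
$\Delta=\dv_g\nabla$ be the Laplacian of $g$. By \cite[\S\S2--3]{RS},
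$|dx_3|^2=9(C_{11}C_{22}-C_{12}^2-x_3^2)=9A_{33}$ and $\Delta x_3=-24x_3$.
This holds in every basis of $\mathfrak t$. Hence $A>0$, and for invariant
functions
$$|df|^2=9A(df,df),\qquad
\Delta f=9\tr(A\Hess f)-24Rf=9\eps\dv(\eps^{-1}A\,\partial_xf).$$
It follows that $\langle\nabla\eps,\nabla f\rangle=-12\eps Rf$, and that
\begin{equation}\label{eqLap}
\begin{gathered}
|\nabla\eps|^2=16q,\qquad \Delta\eps=-36\eps,\\
\Delta s=32q-72s,\qquad \Delta\varphi=36s+18q-24\varphi.
\end{gathered}
\end{equation}

\begin{lemma}\label{lemQ}
For $x\ne0$ put $\gamma=\eps(Rq/q-2)$. Then
$\Delta q=9N|Z|^2+\mathcal F(\eps,q,\gamma)$, where $Z$ is a tensor which
vanishes if $\varphi$ is radial, and
$$\mathcal F(\eps,q,\gamma)=18\gamma^2
-\frac{(3\eps\gamma+2q)^2}{2(\eps^2+q)}-42q+54\eps^2 .$$
\end{lemma}
\begin{proof}
Let $B=C^{-1}RC$. We have $\Hess q=R^2C+3RC+2C$. Differentiating
\eqref{eqStar} gives $\tr B=R\log N$ and
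$\tr(C^{-1}R^2C)=R^2\log N+\tr B^2$. Substitute these in
$\frac19\Delta q=N\tr(C^{-1}\Hess q)-(R^2-R)q-\frac83Rq$ to get
$$\tfrac19\Delta q=N\big(\tr B^2-(\tr B)^2\big)-\tfrac43Rq-2q+6s.$$
In a $C$-orthonormal basis beginning with $x/\sqrt q$, the matrix $B$ is
symmetric with first diagonal entry $\beta=Rq/q-2$. The other two diagonal
entries add up to $\beta'=R\log N-\beta=-(s\beta+\frac23q)/N$. With
$Z=B-\diag(\beta,\beta'/2,\beta'/2)$ we have
$\tr B^2-(\tr B)^2=|Z|^2-2\beta\beta'-\frac12\beta'^2$, and the formula
follows.
\end{proof}

\section{Relation to toric $G_2$ manifolds}\label{secG2}

Let $r$ be the radial function on the cone, and put
\begin{equation}\label{eqCoords}
p=r^3x,\qquad t=\tfrac34r^4\eps,\qquad V=r^{-2}C^{-1}.
\end{equation}
The cone is a toric $G_2$ manifold with multi-moment maps $\frac13(p,\pm t)$,
and $V$ is the inverse Gram matrix of the $X_i$. The sign is a convention,
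which affects only the overall sign of $\Theta$ below. We write
$\partial_i=\partial_{p_i}$ and sum over repeated indices.

\begin{theorem}[{\cite[\S3]{MS}}]\label{thmMS}
On the free part of a toric $G_2$ manifold,
\begin{equation}\label{eqMS}
\partial_iV_{ij}=0,\qquad
\partial_t^2V_{ij}+\partial_k\partial_l(V_{ij}V_{kl}-V_{ik}V_{jl})=0 .
\end{equation}
The metric is
$V^{-1}(\theta,\theta)+\frac19\big((\adj V)(dp,dp)+\det V\,dt^2\big)$, where
$\theta$ is a connection with curvature
\begin{equation}\label{eqTheta}
\Theta_i=\tfrac13\big(\tfrac12\epsilon_{ljk}\,\partial_tV_{il}\,dp_j\wedge dp_k
+\epsilon_{ijk}\,\partial_j(\adj V)_{kl}\,dp_l\wedge dt\big).
\end{equation}
Conversely, if a symmetric matrix $V>0$ solves \eqref{eqMS}, then $\Theta$ is
closed, and any $\T$-bundle with a connection of curvature $\Theta$ carries a
torsion-free toric $G_2$ structure with this metric and these multi-moment
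maps.
\end{theorem}

We now rewrite \eqref{eqStar} in a form which does not degenerate at $\eps=0$.
Let $\HH=\{(p,t)\in\R^4\setminus0:t\ge0\}$ and
$\mathcal E=3p\cdot\partial_p+4t\partial_t$. A function has \emph{degree} $d$
if $\mathcal Ef=d\cdot f$. The space $\Sigma$ of flow lines of $\mathcal E$ in
$\HH$ is a closed $3$-ball with boundary $\Sp^2=\{|p|=1,t=0\}$. By a
\emph{chart} we mean the slice $p_3=1$, after any rotation of $p$, with
coordinates $z=(p_1,p_2,t)$. In a chart the indices $a,b$ run over $1,2$, and
we put $\hat F=(F_{ab})$, $\hat C=(C_{ab})$.

Let $D=t^{-1}\partial_t$. For $F$ of degree $3$ on $\HH$ with $F_t=F_{ttt}=0$
on $t=0$, define
$$G=\tfrac54DF,\qquad U=-DG,\qquad H=\Hess F+\tfrac15G\,dt^2 .$$
Homogeneity gives $H(\mathcal E,\cdot)=0$. Note that $F_{pt}=\frac45tG_p$ and
$H_{tt}=G+\frac45tG_t$.

\begin{defn}
Such an $F$ is \emph{admissible} if, on all of $\HH$, $G>0$, $U>0$, and $H$ is
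positive semidefinite of rank $3$. A \emph{potential} is a smooth admissible
$F$ with
\begin{equation}\label{eqPot}
\adj H=\tfrac19G^{17/5}\,\mathcal E\otimes\mathcal E .
\end{equation}
Its \emph{density} is the function
$m=-\frac9{20}U_t/G=\frac9{128}\partial_t^5F/G$ on $t=0$.
\end{defn}

Since $H(\mathcal E,\cdot)=0$, \eqref{eqPot} is a scalar equation. For $t>0$
it says $\det F_{pp}=\frac{16}9t^2G^{17/5}$. In a chart it says that the
restriction of $H$, still denoted by $H$, has determinant $G^{17/5}$.

\begin{lemma}\label{lemDict}
Let $F$ be a potential. Put $r=G^{-1/5}$, define $x,\eps$ by
\eqref{eqCoords}, and put $y=F_p$, $\varphi=x\cdot y+\frac38\eps^2$. Then $x$
identifies the interior of $\Sigma$ with a bounded domain $\Omega$, star-shaped
about $0$, on which $\varphi$ satisfies the hypotheses of theorem
\ref{thmMN}. Moreover
\begin{equation}\label{eqDict}
N=\tfrac{20}9r^{-13}U^{-1},\qquad C=r^3F_{pp}+9Nr^4\,r_p\otimes r_p .
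\end{equation}
The metric on the orbit space is $\bar g=H/(9Nr^3)$, and
$\eps^{-1}dx=\frac9{20}U\,dz$ as measures in a chart. On $t=0$ the
$t$-derivatives of $r,x,y,s,\varphi$ vanish, and
\begin{equation}\label{eqBdry}
\partial_t(N^{-1})=-r^8m,\qquad \partial_tC=r^8m\,Cx\otimes Cx,\qquad
\partial_tV=-m\,p\otimes p .
\end{equation}
\end{lemma}
\begin{proof}
The function $r$ has degree $1$, and $r_t=\frac15r^6tU>0$ for $t>0$. So
$\{r=1,t>0\}$ is a graph over $\Omega=\{0\}\cup\{p:r(p,0)<1\}$. Euler's
identity gives $F=r^3(x\cdot y+\frac35\eps^2)$. Comparing its differential on
$r=1$ with $y\cdot dp+\frac45t\,dt$ gives $x\cdot dy=-\frac38d(\eps^2)$. Thus
$y=\partial_x\varphi$ and $\eps^2=\frac83(\varphi-R\varphi)=s$.

Differentiating $s(p/r^3)=\frac{16}9t^2r^{-8}$ gives
$$N\,dr=\tfrac13r^{-2}Cx\cdot dp+\tfrac49r^{-7}t\,dt .$$
This gives the formula for $N$, and $Cx=3Nr^2r_p$. Differentiating $y(p/r^3)$
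then gives $F_{pp}=r^{-3}(C-Cx\otimes Cx/N)$. This is the formula for $C$, and
it shows that $C>0$. It also gives $\det F_{pp}=r^{-9}s\det C/N$, so
\eqref{eqPot} is equivalent to \eqref{eqStar}.

On $r=1$ we have $H=C(dx,dx)+dt^2$, which is $9N\bar g$ by theorem
\ref{thmMS}. The two measures are the expressions for
$27\sqrt N\vol_{\bar g}$ in the coordinates $x$ and $z$. Finally, the
$t$-derivatives of $F$ and $r$ vanish along $t=0$, hence so do those of their
$p$-derivatives, and \eqref{eqBdry} follows from \eqref{eqDict}.
\end{proof}

So $\bar g$, $C$ and $N$ are smooth and positive on the closed ball $\Sigma$.
The operator $\Delta$ is elliptic up to the boundary, and $\partial_t$ is an
inward normal there. At the boundary we write
$\partial_\eps=\frac34r^4\partial_t$.

The function $h=F(\cdot,0)$ is the support function of a convex body
$K\subset\R^3$, and $y|_{\Sp^2}$ is its inverse Gauss map. Since $H_{tt}=G$ and
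$H_{at}=0$ on $t=0$, the area measure of $K$ has density $G^{12/5}=r^{-12}$.
Therefore
\begin{equation}\label{eqArea}
\int_{\Sp^2}p\,G^{12/5}=0,\qquad
\int_{\Sp^2}y_ip_j\,G^{12/5}=\vol(K)\,\delta_{ij}.
\end{equation}
The strictly convex function $F(\cdot,\frac34)$ has recession function $h$. So
$y$ identifies the interior of $\Sigma$ with that of $K$. The Legendre
transform of $F(\cdot,\frac34)$ is $w=-\frac35\eps^{5/4}$, and it solves
\begin{equation}\label{eqW}
\det\Hess_yw=(-\tfrac53w)^{-17/5},\qquad w|_{\partial K}=0,
\end{equation}
an equation of the kind studied by Cheng and Yau \cite{CY}.

Adding a linear function of $p$ to $F$ translates $K$. A change of basis of
$\mathfrak t$ gives the further symmetries
\begin{equation}\label{eqSym}
\tilde F(Pp,\sqrt{\det P}\,t)=\det P\cdot F(p,t),\qquad
P\in\mathrm{GL}^+(3,\R),
\end{equation}
under which $\tilde x=Px$, $\tilde\eps=\sqrt{\det P}\,\eps$ and
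$\tilde y=(\det P)P^{-T}y$. Together these act on $K$ by all
orientation-preserving affine maps. They preserve $E/\vol(K)^{1/4}$, where
$$E=\int_\Omega\eps^{-1}dx .$$

\section{Global properties}\label{secGlobal}

We begin with identities of Pohozaev type.

\begin{lemma}\label{lemPoh}
Every potential satisfies
$$\int_{\Sp^2}p\,m=0,\qquad \int_{\Sp^2}y_ip_j\,m=\tfrac23E\,\delta_{ij},
\qquad \vol K=\tfrac{17}8\int_\Omega s\,dx .$$
\end{lemma}
\begin{proof}
The last identity follows from $\vol K=\int N\,dx=\int(s-\frac38Rs)\,dx$.

The rows of $\eps^{-3}A$ are divergence free. Let $\Omega_e=\{\eps>e\}$ and
$K_e=y(\Omega_e)$. The outward normal of $\Omega_e$ is along $Cx$, and
$ACx=sx$ while $(\adj C)Cx=Nx$. So the divergence theorem gives, for any $f$,
\begin{equation}\label{eqFlux}
\int_{\partial K_e}N^{-1}f\,n_j
=e\int_{\Omega_e}\eps^{-3}A_{jl}\,\partial_{x_l}f\,dx,
\end{equation}
where $n$ is the unit normal of $K_e$. The level set $\eps=e$ is a graph over
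$\Sp^2$, on which $x$ and $y$ differ from their boundary values by $O(e^2)$ in
$C^1$. For $f=1$ or $y_i$, the $e$-derivative of the left side at $e=0$ is
therefore $-\frac34\int_{\Sp^2}fp_jm$, by \eqref{eqBdry}.

For $f=1$ the right side vanishes. For $f=y_i$ its integrand is
$$\eps^{-3}\big(N\delta_{ij}-x_j(Cx)_i\big)
=\big(\eps^{-1}+\tfrac34R\eps^{-1}\big)\delta_{ij}
-\tfrac34x_j\partial_{x_i}\eps^{-1}.$$
Integrating by parts, the right side is
$\delta_{ij}\int_{\Omega_e}(\frac32-\frac e{2\eps})\,dx$. Its derivative at
$e=0$ is $-\frac12E\delta_{ij}$.
\end{proof}

Below, $c$ denotes positive constants, and $f\asymp f'$ means
$f/c\le f'\le cf$. For the rest of this section $F$ is a potential with
\begin{equation}\label{eqHyp}
m\ge0,\qquad B_{1/c_0}(0)\subset K\subset B_{c_0}(0),
\end{equation}
and constants depend on $F$ only through $c_0$.

\begin{prop}\label{propC2}
We have $C\le c$, $r\asymp|p|^{1/3}+t^{1/4}$, $E\asymp1$ and
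$\int_{\Sp^2}m\le c$. All derivatives of $F$ are bounded on compact subsets of
$\{t>0\}$.
\end{prop}
\begin{proof}
Compare $w$ with $|y|^2-c_0^2-1$ on $K$, and with a small positive multiple of
$|y|^2-c_0^{-2}$ on $B_{1/c_0}$. By \eqref{eqW} this gives $|w|\le c$ and
$|w(0)|\ge1/c$. Aleksandrov's maximum principle, applied on
$\{w<-\delta/2\}$, keeps $\{w\le-\delta\}$ a definite distance from
$\partial K$. The interior estimates of Pogorelov, Evans--Krylov and Schauder
\cite[Ch.~17]{GT} then bound all derivatives of $w$ on each set
$\{s\ge\delta\}$. On such a set $\Hess w\asymp I$, so $C\ge1/c(\delta)$ by
\eqref{eqDict}.

As a function of $y$, $-\frac38s$ has gradient $x$ and Hessian $C^{-1}>0$.
Hence $\varphi\ge\frac38s|_{y=0}$, and for some constant $L$
\begin{equation}\label{eqPhi}
1/L\le\varphi\le c_0|x|+\tfrac38s .
\end{equation}
A Killing field $X$ satisfies $\Delta|X|^2=2|\nabla X|^2-10|X|^2$. Since
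$\nabla X$ is skew, $|\nabla|X|^2|^2\le2|X|^2|\nabla X|^2$. So
$\Delta\log|X|^2\ge-10$. For a unit vector $v\in\R^3$ put
$$\Xi=\log C(v,v)-\tfrac12\log\varphi+Ls .$$
By \eqref{eqLap} and \eqref{eqPhi}, $\Delta\Xi\ge2+L(23q-90s)$, which is
positive near $\partial\Sigma$. Since $m\ge0$, \eqref{eqBdry} gives
$\partial_t\Xi\ge0$ on $\partial\Sigma$. By Hopf's lemma the maximum of $\Xi$
is attained at an interior point, where $90s\ge2/L+23q$. At that point
$s\ge1/c$, so $C\ge1/c$. Also $\det C=s+q\le5s\le c$ there, so $C\le c$.

Thus $\Xi\le c$ everywhere, and $C\le c\sqrt\varphi\le c\sqrt{1+|x|}$. Since
$A\ge0$ we get $|x|^2\le\tr\adj C\le c(1+|x|)$. So $x$ and $C$ are bounded.
With \eqref{eqPhi} this gives $|x|+\eps\asymp1$, which is the estimate for
$r$. The interior bounds for $F$ now follow from those for $w$.

The functions $s$ and $\varphi$ have zero normal derivative, so $\Delta s$ and
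$\Delta\varphi$ integrate to zero against $\eps^{-1}dx$. By \eqref{eqLap},
$\int\varphi\,\eps^{-1}dx$ is a fixed multiple of $\int\eps\,dx\le c$. Hence
$E\le c$. Also $E\ge1/c$, since $\Omega$ contains a ball of fixed size.
Finally $\int m\le c_0\int hm=2c_0E$.
\end{proof}

By John's lemma and \eqref{eqSym}, every potential with $m\ge0$ satisfies
\begin{equation}\label{eqEVol}
E\asymp\vol(K)^{1/4}
\end{equation}
with universal constants.

For estimates at the boundary we work in a chart and extend $F,G,U$ evenly
in $t$. Let $\partial$ denote the gradient in $z$.

\begin{lemma}
The even extensions satisfy
\begin{gather}
\det H=G^{17/5},\qquad H=\partial^2F+\tfrac15G\,dt^2,\tag{A}\\
\tr(H^{-1}\partial^2G)=\tfrac85H^{tt}\hat F^{ab}G_aG_b
+\big(\tfrac94H^{tt}-\tfrac{17}4G^{-1}\big)U,\tag{B}\\
\dv\dv T=-2m\,\delta_{\{t=0\}},\qquad T=SU+Q .\tag{C}
\end{gather}
Here upper indices denote inverse matrices,
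$S=\frac9{20}\diag(r^{12}\adj\hat F,\,r^{17}\det\hat F)$, and the matrix $Q$
is quadratic in $\partial G$ with coefficients smooth in $(G,\hat F)$. On any
fixed ball,
\begin{equation}\label{eqBasic}
\begin{gathered}
G\asymp1,\qquad H\asymp I,\qquad |\partial G|^2\le cU,\\
U\ge1/c,\qquad T\asymp UI,\qquad \textstyle\int U\le c .
\end{gathered}
\end{equation}
\end{lemma}
\begin{proof}
(A) is \eqref{eqPot}. To get (B), apply $D$ to the logarithm of (A), using
$$DH_{ab}=\tfrac45G_{ab},\quad DH_{at}=\tfrac45(G_{at}+G_a/t),\quad
DH_{tt}=\tfrac45G_{tt}-\tfrac95U,$$
and $H^{at}=-\frac45tH^{tt}\hat F^{ab}G_b$. In the second equation of
\eqref{eqMS} with $i=j=3$, the terms with $k=3$ or $l=3$ vanish. So for $t>0$
it reads $\dv\dv T=0$, where
$$T=\diag(V_{33}V_{ab}-V_{3a}V_{3b},\,V_{33})
=N^{-1}\diag(r^{-4}\adj\hat C,\,r^{-2}\det\hat C).$$
By \eqref{eqBdry}, $\partial_tV_{33}=-m$ on $t=0$, which gives the source term.
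By \eqref{eqDict}, $\hat C$ is $r^3\hat F$ plus $N$ times a matrix of rank at
most one which is quadratic in $\partial G$. This gives $T=SU+Q$.

We have $F_{pp}\le r^{-3}C\le c$ and $H_{tt}\le G$, so $H\asymp I$ by (A).
Then $\hat C\asymp I$, and $T\asymp UI$. The bound on $C$ gives $N\le c$ and
$N|r_p|^2\le c$. Also $G_t^2=t^2U^2\le cUs/N\le cU$. Finally $\int U\le cE$.
\end{proof}

We use the interior theory of equations in double divergence form
\cite{EM,DEK}. Let $S>0$ be of class $C^\alpha$, let $u\in L^{\ell_0}$ for some
$\ell_0>1$, and suppose that $\dv\dv(Su-f)=0$. If $f$ is in $L^\ell$,
$1<\ell<\infty$, or in $C^\alpha$, then locally so is $u$, with estimates.
This follows by freezing coefficients, because for constant $S$ the map
$f\mapsto u$ is a Calder\'on--Zygmund operator.

\begin{prop}\label{propReg}
\begin{enumerate}
\item[(i)] In each chart, $F$, $G$ and $U$ are locally bounded in
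$C^{2,\alpha}$, $W^{2,\ell}$ and $L^\ell$ respectively, for all $\alpha<1$ and
$\ell<3$.
\item[(ii)] Suppose that $m=\tau G^{12/5}+m'$ on an open set
$O\subset\Sp^2$, with $0\le\tau\le1$. Then near each point of $O$ all
derivatives of $F$ on $\HH$ are bounded in terms of $c_0$ and the derivatives
of $m'$.
\end{enumerate}
\end{prop}
\begin{proof}
All estimates are local, and $\chi$ denotes a cut-off function.

\emph{Step 1.} Let $\zeta=(|z-z_0|^2+\rho^2)^{1/2-\alpha_0}$. Since
$T\asymp UI$, there is a fixed small $\alpha_0>0$ for which
$$\tr(T\partial^2\zeta)\ge c^{-1}U\,(|z-z_0|^2+\rho^2)^{-1/2-\alpha_0}.$$
Test (C) with $\chi\zeta$, where $\chi=1$ near $z_0$. This gives
$\int_{B_\rho(z_0)}U\le c\rho^{1+2\alpha_0}$. As $|\partial G|^2\le cU$,
Morrey's lemma bounds $G$ in $C^{\alpha_0}$. Now (A) is a concave uniformly
elliptic equation for $F$ with H\"older data. So $F$ is bounded in
$C^{2,\alpha_1}$ for some $\alpha_1>0$ \cite[Theorems 6.6 and 8.1]{CC}, and
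$H$ and $S$ are H\"older continuous.

\emph{Step 2.} We use Aleksandrov's estimate in its familiar dual form. Given
a smooth $f>0$ on a closed ball, let $\zeta$ be the convex solution of
$\det\partial^2\zeta=f^3$ with zero boundary values. Then
$|\zeta|+|\partial\zeta|\le c\|f\|_{L^3}$ on the support of $\chi$, and
$\tr(T\partial^2\zeta)\ge Uf/c$. Testing (C) with $\chi\zeta$ gives
$\int\chi Uf\le c\|f\|_{L^3}$. So $U$ is bounded in $L^{3/2}$.

\emph{Step 3.} Write (C) as $\dv\dv(SU+Q-\Gamma I)=0$, where $\Gamma$ is the
Newtonian potential of the localized source. It is bounded in $L^\ell$ for all
$\ell<3$. Suppose that $U$ is bounded in $L^\ell$. By (B), $G$ is bounded in
$W^{2,\ell}$. Interpolation with $C^{\alpha_0}$ \cite{Nir} bounds
$|\partial G|^2$, hence $Q$, in $L^{\vartheta\ell}$, where
$\vartheta=\frac{2-\alpha_0}{2-2\alpha_0}>1$. So $U$ is bounded in
$L^{\ell'}$ whenever $\ell'\le\vartheta\ell$ and $\Gamma$ is bounded in
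$L^{\ell'}$. Iterating gives the claims in (i) for $U$ and $G$. In particular
$\partial G$ is bounded in every $L^\ell$, $\ell<\infty$. Differentiating (A)
then bounds $F$ in every $W^{3,\ell}$, which proves (i).

\emph{Step 4.} Near $O$ the density is bounded, so $\Gamma$ is bounded in
$C^\alpha$. Step 3 then bounds $U$ in every $L^\ell$, and $G$ in
$C^{1,\alpha}$. Using (C), (B) and (A) in turn, we obtain the case $j=0$ of a
bound on
$$(U,G,F)\in C^{j,\alpha}\times C^{j+2,\alpha}\times C^{j+4,\alpha}
\quad\text{on } t\ge0.$$
Assume this bound for some $j$. Then $f=U\dv S+\dv Q$ is bounded in
$C^{j,\alpha}$, and (C) is the conormal problem
$$\dv(S\,\partial U+f)=0\ \text{ for }t>0,\qquad
(S\,\partial U+f)\cdot\partial_t=-m\ \text{ on }t=0.$$
Schauder theory bounds $U$ in $C^{j+1,\alpha}$. Then (B) and (A), with the
boundary conditions $G_t=F_t=0$, complete the case $j+1$.
\end{proof}

\begin{remark}\label{remReg}
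The induction in Step 4 is also a regularity statement: an admissible
$C^{6,\alpha}$ solution of \eqref{eqPot} for which $m-\tau G^{12/5}$ is smooth
is itself smooth. On a ball where (C) has no source, Steps 3 and 4 give
interior smoothness and estimates on the whole ball. They need only (A)--(C),
the first line of \eqref{eqBasic}, and the conclusions of Steps 1 and 2.
\end{remark}

\section{Radial solutions}\label{secRadial}

Radial solutions do not give complete manifolds \cite[\S6]{Dix}, but one of
them is the starting point of our degree argument. It is smooth at $x=0$. Its
double fails to be smooth because its density is positive.

\begin{lemma}\label{lemRadial}
There is a rotationally invariant potential with $\max\eps=1$. It satisfies
$q=\Psi(\eps)$, where $\Psi$ is smooth on $[0,1]$, positive on $[0,1)$, and
$$\Psi(1)=0,\qquad\Psi'(1)=-\tfrac32,\qquad\Psi'(0)>0,\qquad
2\Psi-\eps\Psi'>0 .$$
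\end{lemma}
\begin{proof}
Let $\rho=|x|$, $\sigma=\rho^2$ and $b=\varphi_\rho/\rho$. Then \eqref{eqStar}
becomes
$$2\sigma b_\sigma=\frac s{b^2-\sigma}-b,\qquad
\sigma s_\sigma=-\frac43\,\frac{\sigma s}{b^2-\sigma},\qquad
\varphi=\sigma b+\tfrac38s .$$
At $(\sigma,b,s)=(0,1,1)$ this is a Briot--Bouquet system with exponents
$-\frac32$ and $0$. Neither is a positive integer, so there is an analytic
solution through this point. The functions $\eta=s/q=b^2/\rho^2-1$ and
$\kappa=\varphi_{\rho\rho}/b$ satisfy
$$R\eta=(2\kappa-4)(1+\eta),\qquad
R\log\kappa=3(1-\kappa)-2(\kappa-\tfrac23)/\eta .$$
They determine the solution through $b=\rho\sqrt{1+\eta}$, $q=\kappa\rho^2b$
and $s=\eta q$. As $\rho\to0$ we have $\kappa\to1$ and $\eta\to\infty$. The
second equation keeps $\kappa$ in $(\frac23,\frac32)$ while $\eta>0$. Hence
$\eta$ decreases to $0$ at a finite radius.

Put $e=\sqrt\eta$ and $\xi=(\kappa-\frac23)/e>0$. Dividing the two equations
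gives
$$\frac{d\xi}{de}=\frac{3\xi^2}{2-\kappa}+f(e^2,\kappa),\qquad
\kappa=\tfrac23+e\xi,$$
where $f(\eta,\kappa)$ is smooth for $\eta>-1$, $\kappa<2$. Thus
$d\xi/de\ge-c$ for small $e$, and $\xi$ stays bounded as $e\downarrow0$. So
$\xi$ is smooth up to $e=0$. The same then holds for $\rho$, $b$, $q>0$ and
$\eps=e\sqrt q$.

The graph $\{(x,\frac34\eps)\}\subset\HH$ is therefore smooth up to its
boundary and transverse to $\mathcal E$. It is the level set $r=1$ of a smooth
function $r$ of degree $1$. Put $F=r^3(x\cdot y+\frac35s)$. The computation in
lemma \ref{lemDict}, read backwards, gives $G=r^{-5}$, \eqref{eqDict} and
\eqref{eqPot}. So $F$ is a potential.

Near $x=0$ we have $q=\sigma+O(\sigma^2)$ and
$\eps=1-\frac23\sigma+O(\sigma^2)$, which gives the claims at $\eps=1$. The
inequality $2\Psi>\eps\Psi'$ is clear at the endpoints, and elsewhere it says
that $R\eta<0$. By \eqref{eqBdry},
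\begin{equation}\label{eqRatio}
m/G^{12/5}=\tfrac43\,q^{-2}\partial_\eps q\quad\text{on }\Sp^2
\end{equation}
for any potential. Here $m$ is constant on $\Sp^2$, and it is positive by
lemma \ref{lemPoh}. So $\Psi'(0)>0$.
\end{proof}

Scaling by \eqref{eqSym} gives radial potentials $F_\lambda$ with
$\max\eps=\lambda$ and $q=\Psi_\lambda(\eps):=\lambda^2\Psi(\eps/\lambda)$. For
these, \eqref{eqRatio} is a constant $a_\lambda=a_1\lambda^{-3}$. Let $F_*$ be
the one with $a_\lambda=1$.

\begin{prop}\label{propRigid}
Every potential with $m=G^{12/5}$ lies in the orbit of $F_*$ under
translations and $\mathrm{SL}(3,\R)$. Every $C^{6,\alpha}$ solution of the
linearization at $F_*$ of \eqref{eqPot} and of $m=G^{12/5}$ is tangent to this
orbit.
\end{prop}
\begin{proof}
Let $\lambda\ge\max\eps$ be least such that $\zeta=q-\Psi_\lambda(\eps)\le0$ on
$\Sigma$. Then $\zeta$ vanishes somewhere: at $x=0$ if $\lambda=\max\eps$, and
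by minimality otherwise. Put $\gamma_0=-\frac43\Psi_\lambda'(\eps)-2\eps$, so
that $\gamma=\gamma_0+\eps R\zeta/q$. Lemma \ref{lemQ} for $F$ and for
$F_\lambda$, together with \eqref{eqLap}, gives
\begin{equation}\label{eqZeta}
\Delta\zeta=9N|Z|^2+\mathcal F(\eps,q,\gamma)
-\mathcal F(\eps,\Psi_\lambda,\gamma_0)-16\Psi_\lambda''\,\zeta .
\end{equation}
Since $\mathcal F$ is convex in $\gamma$,
$$\Delta\zeta\ge\langle Y,\nabla\zeta\rangle+c\,\zeta,\qquad
Y=-\frac{\mathcal F_\gamma(\eps,q,\gamma_0)}{12q}\nabla\eps .$$
The field $Y$ is bounded away from $x=0$, up to $\partial\Sigma$. If $\zeta$
vanishes at $x=0$, then $\lambda=\max\eps$. In that case $\gamma_0$ and
$\mathcal F_\gamma$ are $O(|x|^2)$, so $Y$ is bounded near $x=0$ as well.

Suppose that $\zeta\not\equiv0$. By the strong maximum principle and Hopf's
lemma, there is a boundary point with $\zeta=0$ and $\partial_\eps\zeta<0$.
There \eqref{eqRatio} gives $1<a_\lambda$.

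On the other hand, write $x=\varrho x_0$ with $x_0\in\partial\Omega$ and
$0<\varrho\le1$. Integrating $\eps R\eps=-\frac43q$ along the ray gives
$$\log\frac1\varrho\ge\int_0^{\eps(x)}\frac{3e\,de}{4\Psi_\lambda(e)},$$
with equality for $F_\lambda$. So $\eps$ is at most its value for $F_\lambda$
at the same $\varrho$. By lemma \ref{lemPoh} and \eqref{eqArea}, whenever
$m/G^{12/5}$ is constant it equals
$\frac{16}{51}\int_\Omega\eps^{-1}\big/\int_\Omega\eps^2$. The distribution of
$\varrho$ under normalized Lebesgue measure is the same for all star-shaped
domains. Hence $1\ge a_\lambda$, a contradiction.

So $\zeta\equiv0$, and $s$ is the same function of $\varrho$ as for
$F_\lambda$. Its Taylor expansion at $x=0$ shows that $\varrho^2$ is a
quadratic form. After acting by $\mathrm{SL}(3,\R)$, $\Omega$ is a ball. It has
the same radius as for $F_\lambda$, because $\det C=\lambda^2$ at $x=0$ in both
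cases. Now $s$ determines $\varphi$ up to a linear function, so $F$ is a
translate of $F_\lambda$, and $F_\lambda=F_*$.

For the second claim, denote first variations by dots, and take $\lambda$ with
$F_\lambda=F_*$. Since $Z=0$ for $F_*$, linearizing \eqref{eqZeta} gives a
homogeneous linear elliptic equation for $\dot\zeta$ with bounded
coefficients. Varying the scale of $F_*$ gives the positive solution
$\zeta_0=2\Psi_\lambda-\eps\Psi_\lambda'$. So $u=\dot\zeta/\zeta_0$ attains its
extrema on $\partial\Sigma$. By \eqref{eqRatio}, the linearized boundary
condition is $2\Psi_\lambda(0)\,\partial_\eps u=3\Psi'_\lambda(0)\,u$. This
rules out a positive maximum and a negative minimum, so $\dot\zeta=0$.

Since $q=-\frac38Rs$, this says that $\dot s$, taken at fixed $x$, solves a
first order linear equation along each ray. The function $Rs$ solves the same
equation, so $\dot s/Rs$ is constant on rays. By Taylor expansion at $0$ it
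equals $\beta(x)/|x|^2$ for a quadratic form $\beta$. Linearizing $\det C=s$ at
$x=0$ shows that $\beta$ is trace-free. After subtracting the action of an
element of $\mathfrak{sl}(3,\R)$ we have $\dot s=0$, and what remains is a
translation.
\end{proof}

\section{Solutions with prescribed density}\label{secDegree}

\begin{theorem}\label{thmMink}
Every smooth $m_0>0$ on $\Sp^2$ with $\int p\,m_0=0$ is the density of a
potential. After a translation, \eqref{eqHyp} holds with $c_0$ depending only
on an upper bound for $\int m_0$ and a positive lower bound for
$\min_{|e|=1}\int(e\cdot p)_+m_0$.
\end{theorem}

Fix $0<\alpha<1$. Let $\mathcal X$ be the space of $C^{6,\alpha}$ functions of
degree $3$ on $\HH$ with $F_t=F_{ttt}=0$ on $t=0$. Let
$\mathcal U\subset\mathcal X$ be the open set of admissible functions. Let
$\mathcal Y$ be the space of $C^{4,\alpha}$ functions of degree $0$ with
$f_t=f_{ttt}=0$ on $t=0$. For $F\in\mathcal U$, define $\mathcal N(F)$ by
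$\adj H=\frac19e^{\mathcal N(F)}G^{17/5}\mathcal E\otimes\mathcal E$. In a
chart, $\mathcal N(F)=\log\det H-\frac{17}5\log G$.

We claim that $\mathcal N(F)\in\mathcal Y$. Write
$G=G_0+G_2t^2+G_3t^3+O(t^4)$. The only odd term of order at most $3$ in
$\log\det H$ comes from $H_{tt}=G+\frac45tG_t$. It equals
$\frac{17}5G_3t^3/G_0$, and so it cancels in $\mathcal N(F)$.

Let $m_*$ be the constant density of $F_*$ on $\Sp^2$. Choose a smooth path
$m_\tau$, $0\le\tau\le1$, of convex combinations of $m_0$ and $m_*$, starting
at $m_0$ and equal to $m_*$ for $\tau\ge\frac12$. Let $\Pi F$ be the $L^2$
projection of $F|_{\Sp^2}$ to the linear functions. Define
$\Phi_\tau:\mathcal U\to\mathcal Y\times C^{1,\alpha}(\Sp^2)$ by
$$\Phi_\tau(F)=\big(\mathcal N(F),\
m(F)-\tau G^{12/5}-(1-\tau)m_\tau-\Pi F\big).$$

\begin{lemma}\label{lemFred}
The derivative of $\Phi_\tau$ is everywhere Fredholm of index $0$.
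\end{lemma}
\begin{proof}
In a chart, the derivative of $\mathcal N$ is
$\tr(H^{-1}\partial^2)+(\frac14H^{tt}-\frac{17}4G^{-1})D$. So $d\Phi_\tau$
belongs to the following convex set of operators
$\mathcal X\to\mathcal Y\times C^{1,\alpha}$. The first component is elliptic
of second order with $C^{4,\alpha}$ coefficients. In charts it is
$\tr(\mathsf A\,\partial^2)+\mathsf cD$ plus lower order terms, where
$\mathsf A>0$, and $\mathsf A^{at}=0$, $\mathsf c=-4\mathsf A^{tt}$ on $t=0$.
The second component is a positive function times $\partial_t^5$, plus a
compact operator.

Freeze the coefficients at a boundary point and change the tangential
coordinates linearly. This gives $\Delta_0-4D$, with $\Delta_0$ the Euclidean
Laplacian. Suppose that $(\Delta_0-4D)u=f$, and put $u_1=Du$, $u_2=D^2u$. Since
$D\Delta_0=\Delta_0D+2D^2$,
\begin{equation}\label{eqTri}
\Delta_0u_2=D^2f,\qquad\Delta_0u_1=Df+2u_2,\qquad\Delta_0u=f+4u_1 .
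\end{equation}
On $t=0$ we have $\partial_tu_2=\frac18\partial_t^5u$ and
$\partial_tu_1=\partial_tu=0$. The Schauder estimates for these three Neumann
problems, and interpolation, give for $u$ supported in a fixed ball
$$\|u\|_{C^{6,\alpha}}\le c\big(\|f\|_{C^{4,\alpha}}
+\|\partial_t^5u|_{t=0}\|_{C^{1,\alpha}}+\|u\|_{C^0}\big).$$
The usual patching argument, with cut-off functions even in $t$, now shows
that every operator in our set has finite dimensional kernel and closed range.
By convexity they all have the same index.

To compute it, identify functions with their restrictions to the unit
hemisphere. Extend $u$ and $f$ to be homogeneous of degrees $\frac12$ and
$-\frac32$ in the ordinary sense. These identifications commute with
$t\mapsto-t$, so the operator $(\Delta_{\R^4}-4D,\partial_t^5)$ belongs to our
set. No nonzero harmonic function on $\HH$ of non-integer homogeneity has zero
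Dirichlet or Neumann data. Hence the Neumann problems \eqref{eqTri}, now in
$\R^4$, have unique homogeneous solutions for all data. For these solutions
$\partial_tu_1-tu_2$ is harmonic and vanishes on $t=0$, so it is zero. The same
then holds for $\partial_tu-tu_1$. Thus this operator is an isomorphism.
\end{proof}

\begin{lemma}\label{lemCpt}
Every zero of $\Phi_\tau$ is a potential with $\Pi F=0$. The zeros with
$0\le\tau<1$ lie in a compact subset of $\mathcal U$, and they satisfy
\begin{equation}\label{eqIso}
\int_{\Sp^2}y_ip_j\,m_\tau=\lambda\delta_{ij}\quad\text{for some }\lambda.
\end{equation}
\end{lemma}
\begin{proof}
A zero is smooth by remark \ref{remReg}. Integrating the boundary equation
against $p$ gives $\Pi F=0$, by lemma \ref{lemPoh} and \eqref{eqArea}. So
$m>0$, and the Steiner point of $K$ is the origin. Integrating against
$y_ip_j$ gives \eqref{eqIso}, with
\begin{equation}\label{eqSize}
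\tau\vol K+(1-\tau)\lambda=\tfrac23E .
\end{equation}
The integrals in \eqref{eqIso} do not change when $K$ is translated. Putting
one end of a diameter of $K$ at the origin gives
$3\lambda=\int hm_\tau\ge\operatorname{diam}(K)/c$. For a unit vector $e$,
$\lambda=\int(e\cdot y)(e\cdot p)m_\tau$ is at most $c$ times the width of $K$
in the direction $e$. So all widths of $K$, and hence its inradius, are
comparable to $\lambda$. By \eqref{eqEVol} and \eqref{eqSize},
$\tau\lambda^{9/4}+(1-\tau)\lambda^{1/4}\asymp1$. Thus $\lambda\asymp1$, and
\eqref{eqHyp} holds after a bounded translation.

Propositions \ref{propC2} and \ref{propReg} now bound all derivatives of $F$.
The functions $G$ and $U$ are bounded below on the unit hemisphere, so any
limit is again admissible, by \eqref{eqPot}.
\end{proof}

\begin{lemma}\label{lemEnd}
For $\tau<1$ close to $1$, $F_*$ is the only zero of $\Phi_\tau$, and
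$d\Phi_\tau$ is invertible there.
\end{lemma}
\begin{proof}
Let $\frac12\le\tau<1$. Then $\Phi_\tau(F_*)=0$. The divergence theorem gives
$\int_{\Sp^2}y_ip_j=\int_{\Sp^2}h\,(4p_ip_j-\delta_{ij})$. So by lemma
\ref{lemCpt} every zero satisfies the linear condition
\begin{equation}\label{eqGauge}
F|_{\Sp^2}\text{ is orthogonal to the spherical harmonics of degrees $1$ and
$2$.}
\end{equation}
Elements of $\ker d\Phi_\tau(F_*)$ also satisfy \eqref{eqGauge}. Indeed,
\eqref{eqArea} and \eqref{eqFlux} hold to first order along any solution of
the linearization of \eqref{eqPot}. Differentiating in $e$, so do the first two
identities of lemma \ref{lemPoh}.

Suppose that the lemma fails along a sequence $\tau_n\to1$. By lemma
\ref{lemCpt} and proposition \ref{propRigid}, zeros $F_n$ of $\Phi_{\tau_n}$
subconverge to a point in the orbit of $F_*$ satisfying \eqref{eqGauge}. Its
body is an ellipsoid centred at $0$. In principal axes,
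$\int h\,(p_i^2-p_j^2)$ vanishes only if the $i$th and $j$th axes are equal. So
the limit is $F_*$.

Let $u_n$ be $F_n-F_*\ne0$, or a nonzero element of
$\ker d\Phi_{\tau_n}(F_*)$, scaled to have norm $1$ in $\mathcal X$. Then
$d\Phi_1(F_*)u_n\to0$. By lemma \ref{lemFred}, a subsequence converges to a
nonzero $u\in\ker d\Phi_1(F_*)$, which satisfies \eqref{eqGauge}. By
proposition \ref{propRigid}, $u$ is generated by a translation and a
trace-free symmetric matrix. These contribute harmonics of degrees $1$ and $2$
to $u|_{\Sp^2}$, so both are zero. This contradicts $u\ne0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thmMink}]
Take $\tau_1<1$ as in lemma \ref{lemEnd}. Then
$(\Phi_\tau)_{0\le\tau\le\tau_1}$ is a smooth homotopy of Fredholm maps of
index $0$ with compact zero set. Fredholm maps are locally proper, so the mod
$2$ degree of Smale \cite{Sma} is defined on a neighbourhood of this set, and
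is independent of $\tau$. It is $1$ at $\tau_1$. So $\Phi_0$ has a zero, which
is a potential with density $m_0$. The claim about $c_0$ is contained in the
proof of lemma \ref{lemCpt}.
\end{proof}

\section{The singular orbits}\label{secSing}

We now prove the existence part of theorem \ref{thmMain}. Let
$v_1,\dots,v_k\in\Lambda$ be distinct primitive vectors which span $\R^3$ and
sum to zero. Consider the measure
$$\mathfrak m=\tfrac32\sum_i|v_i|\,\delta_{v_i/|v_i|}$$
on $\Sp^2$, and let $m_n$ be its image under the heat flow at time $1/n$. Then
$m_n>0$, $\int p\,m_n=0$, and $m_n\to0$ smoothly away from the atoms. Theorem
\ref{thmMink} gives potentials $F_n$ with densities $m_n$. Since the $v_i$ span
and sum to zero, $c_0$ can be taken independent of $n$.

By propositions \ref{propC2} and \ref{propReg}, a subsequence converges to a
function $F$, smoothly on $\HH$ away from the rays $\R_+(v_i,0)$. The limit
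satisfies \eqref{eqBasic}, the bounds of proposition \ref{propReg}(i), and
(A)--(C) with source $\mathfrak m$. By remark \ref{remReg}, its even extension
is smooth on the complement of the closed rays in $\R^4$. There
\eqref{eqDict} defines a smooth matrix $V=r^{-2}C^{-1}>0$, even in $t$, which
solves \eqref{eqMS}.

Let $\mathring\Sp$ be the space of flow lines of $\mathcal E$ in this
complement. It is a $3$-sphere with $k$ punctures. On $t>0$, $V$ comes from a
cone by theorem \ref{thmMN}. The same holds on $t<0$, since replacing each
$X_i$ by $-X_i$ changes the sign of $\eps$ and fixes $x$ and $C$. So $\Theta$
is pulled back from a closed form on $\mathring\Sp$.

\begin{lemma}
The period of $\Theta$ around the $i$th puncture is $\pm v_i$.
\end{lemma}
\begin{proof}
Take a small sphere about the puncture which is symmetric under $t\mapsto-t$.
Its equator bounds a disc $O\subset\Sp^2$ containing $v_i/|v_i|$. By
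\eqref{eqTheta} and \eqref{eqBdry}, the curvature of $F_n$ restricts to $O$ as
$-\frac13p\,m_n$ times the area form. By Stokes' theorem, its integral over the
upper half of the small sphere is $\pm\frac13\int_Op\,m_n$, which tends to
$\pm\frac12v_i$. The reflection reverses both the orientation of the sphere
and the sign of $\Theta$, so the lower half contributes the same amount.
\end{proof}

These spheres generate $H_2(\mathring\Sp;\mathbb Z)$. So there is a principal
$\T$-bundle $\mathring M\to\mathring\Sp$ with a connection $\theta$ of curvature
$\Theta$. Theorem \ref{thmMS} gives a torsion-free $G_2$ structure on
$\R_+\times\mathring M$. By lemma \ref{lemDict} and continuity, its metric is
$dr^2+r^2g$, where
\begin{equation}\label{eqMetric}
g=C(\theta,\theta)+\frac{H}{9Nr^3}.
\end{equation}
So $\mathring M$ is a toric nearly K\"ahler manifold with $\mu=p/r^3$. As $v_i$
is primitive, the bundle near the $i$th puncture is
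$\T\times_{\Sp^1}(\R^4\setminus0)$. Here $\Sp^1=\R v_i/\mathbb Zv_i$ acts on
$\R^4$ by the Hopf action. Adding the $k$ central orbits gives a closed
manifold $M$.

\begin{prop}\label{propSmooth}
The nearly K\"ahler structure extends smoothly to $M$, and the added orbits
have weights $v_1,\dots,v_k$.
\end{prop}
\begin{proof}
Fix a puncture. By a change of basis \eqref{eqSym}, we may put it at $z=0$ in
a chart, with $r(0)=1$. Then $\det\hat F(0)=1$ by (A), so we may also assume
that $\hat F(0)=I$. Thus $H(0)=I$ and $S(0)=\frac9{20}I$. Let $\rho=|z|$. We
write $f=O'(\rho^d)$ if $|\partial^jf|\le c_{j,\delta}\,\rho^{d-j-\delta}$ near
$0$ for all $j\ge0$ and $\delta>0$.

\emph{Asymptotics of the potential.} Let $u_0$ be the positive multiple of
$1/\rho$ for which $\Delta_0u_0$ is the source in (C), and let
$U_0=\frac{20}9u_0$. Then
$$\dv\dv\big(S(U-U_0)+(S-S(0))U_0+Q\big)=0 .$$
By proposition \ref{propReg}(i), the last two terms lie in every $L^\ell$,
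$\ell<\infty$. Hence so does $U-U_0$.

Subtract from $F$ its affine part at $0$. Away from $0$, the rescalings
$\lambda^{-2}F(\lambda z)$, $G(\lambda z)$, $\lambda^2U(\lambda z)$ solve
(A)--(C) with no source. By remark \ref{remReg} they are bounded in every $C^j$
on $\frac12\le\rho\le2$, uniformly as $\lambda\to0$. Interpolate these bounds
with the $C^\alpha$ bounds on $\partial^2F$ and $G$, and with the $L^\ell$
bounds on $U-U_0$. This gives
$$H=I+O'(\rho),\qquad r=1+O'(\rho),\qquad N^{-1}=u_0+O'(1).$$

\emph{Asymptotics of the metric.} On homogeneous functions, $\partial_3$ acts
as a combination of $1$, $p_a\partial_a$ and $t\partial_t$. So it preserves
each class $O'(\rho^d)$, and
$F_{a3}=-p_bF_{ab}-\frac43tF_{at}=O'(\rho)$. Now \eqref{eqDict} gives
$\hat C=I+O'(\rho)$ and $C_{a3}=O'(\rho)$. Therefore
$$V_{33}-u_0,\quad V_{a3},\quad(\adj V)_{ab}-u_0\delta_{ab},\quad(\adj V)_{a3}
\quad\text{are all }O'(1).$$
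By \eqref{eqTheta}, $\Theta=(0,0,\frac13{*du_0})+O'(\rho^{-1})$ in the chart.
The error is closed, and radial integration from $0$ gives it a primitive
which is $O'(1)$. We may therefore choose the identification with
$\T\times_{\Sp^1}(\R^4\setminus0)$ so that $\theta=\theta^0+O'(1)\,dz$, where
$\theta^0$ is the standard connection, of curvature $(0,0,\frac13{*du_0})$.

The period of this curvature is $\pm v_i$. So the Gibbons--Hawking metric
$$g_0=(\theta_1^0)^2+(\theta^0_2)^2+u_0^{-1}(\theta_3^0)^2+\tfrac19u_0|dz|^2$$
is smooth and flat on $\T\times_{\Sp^1}\R^4$. If $d$ is the distance to the
central orbit, then $\rho\asymp d^2$, $|dz|\asymp d$ and
$|\theta_3^0|\asymp d^{-1}$. Complete the square in \eqref{eqMetric}:
$$C(\theta,\theta)=C_{ab}(\theta_a+e_a\theta_3)(\theta_b+e_b\theta_3)
+\frac N{\det\hat C}\,\theta_3^2,\qquad e_a=\hat C^{ab}C_{b3}=O'(\rho).$$
Comparing terms gives $|g-g_0|\le c\,d^{1-\delta}$ and
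$|\nabla^{g_0}g|\le c\,d^{-\delta}$ for every $\delta>0$.

\emph{Regularity.} Thus $g$ extends to a metric on $M$ of class $W^{1,\ell}$
for all $\ell<\infty$. The added orbits have codimension $4$, so a cut-off
argument shows that $\mathrm{Ric}=5g$ holds weakly on $M$. Harmonic coordinates
are of class $W^{2,\ell}$. In them the Einstein equation is an elliptic system
\cite{DK}, with right side quadratic in the first derivatives of $g$. So $g$ is
smooth in the atlas of harmonic coordinates. The torus acts by isometries,
hence smoothly.

The $G_2$ form on the cone is bounded, and it is parallel away from a $C^1$
submanifold of codimension $4$. So it is weakly parallel, and hence smooth and
parallel everywhere. This extends the nearly K\"ahler structure. The $i$th
added orbit has stabilizer $\R v_i/\mathbb Zv_i$. By continuity, $\mu=p/r^3$ is
a positive multiple of $v_i$ there.
\end{proof}

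\section{Some topology}\label{secTop}

Let $M$ be any complete toric nearly K\"ahler manifold. By \cite{Dix}, the
action is free outside finitely many orbits with circle stabilizers. At a point
of such an orbit, the circle acts effectively on the tangent space through
$\mathrm{SU}(3)$, fixing the tangent plane of the orbit. So it acts as
$\diag(1,e^{i\phi},e^{-i\phi})$, and the orbit is a pseudoholomorphic torus. In
particular $\mu$ is nonzero there, and spans the Lie algebra of the stabilizer.

\begin{proof}[Proof of theorem \ref{thmMain}]
Proposition \ref{propSmooth} gives existence. Conversely, let $M$ have weights
$v_1,\dots,v_k$. The map $(\mu,\eps)$ has no zeros, since
$\eps^2+C(\mu,\mu)=\det C>0$ on the free part $\mathring M$. By
\cite[Theorem 4.5]{MS}, $(p,t)$ is a local homeomorphism from the orbit space
of the cone to $\R^4$. So it induces a covering
$M/\T\to(\R^4\setminus0)/\R_+\cong\Sp^3$, which must be a homeomorphism. Hence
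the $v_i$ are distinct.

Orient $\mathring M/\T$ using the orientations of $M$ and $\mathfrak t$. The
Chern class of $\mathring M$ on a small sphere about the $i$th puncture is
$\pm v_i$. By the definition of the weight, $(X,Y,v_i)$ is a positive basis of
$\mathfrak t$ exactly when $(X,Y)$ gives the complex orientation of the orbit.
The normal space is $\mathbb C^2$, with its complex orientation and the action
$\diag(e^{i\phi},e^{-i\phi})$. These oriented local models are the same for all
$i$, so the sign is independent of $i$. The small spheres together form a
boundary, so $\sum v_i=0$.

Removing orbits of codimension $4$ does not change $\pi_1$ or $\pi_2$. The
homotopy sequence of the bundle therefore gives
\begin{equation}\label{eqHtpy}
0\to\pi_2(M)\to H_2(\mathring M/\T)\to\Lambda\to\pi_1(M)\to0,
\end{equation}
where the image of the middle map is generated by the $v_i$. Since $\pi_1(M)$
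is finite, the $v_i$ span $\mathfrak t$.
\end{proof}

\begin{proof}[Proof of corollary \ref{corMain}]
By \eqref{eqHtpy}, $M$ is simply connected exactly when its weights generate
$\Lambda$. In that case $H_2(M)=\pi_2(M)\cong\mathbb Z^{k-4}$, and the homology
is torsion-free by duality. The action has no fixed points, so $\chi(M)=0$ and
$b_3=2(k-3)$.

Since $b_1=0$, every class in $H^2(M;\R)$ has an equivariant extension, and so
does $p_1(M)$. By localization \cite{AB}, the cubic form on $H^2$ and the
pairing of $H^2$ with $p_1$ both vanish. The $\mathrm{SU}(3)$ structure makes
$M$ spin. Closed simply connected spin $6$-manifolds with torsion-free homology
are classified by $H^2$, $b_3$, the cubic form and $p_1$ \cite{Wall}. So
$M\cong M_{k-4}$.

The homogeneous structure realizes $M_0$. For $k\ge5$, take
$\Lambda=\mathbb Z^3$, and fix distinct primitive vectors $v_1,\dots,v_{k-2}$
beginning with the standard basis. Let $u$ be minus their sum, and put
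$$v_{k-1}=(j,\,1,\,u_3-1),\qquad v_k=(u_1-j,\,u_2-1,\,1).$$
For all large integers $j$, theorem \ref{thmMain} gives a nearly K\"ahler metric
$g_j$ on $M_{k-4}$ with these weights.

On a compact nearly K\"ahler manifold other than the round sphere, Killing
fields preserve the $\mathrm{SU}(3)$ structure, and the automorphism group has
rank at most $3$ \cite[\S3]{MN}. So $\T$ is a maximal torus of the isometry
group of $g_j$. Maximal tori are conjugate, so $\max|\det(v_a,v_b,v_c)|$, taken
over all triples of weights, is an isometry invariant. It is at least $j$.
Hence the $g_j$ fall into infinitely many isometry classes. They have the same
Einstein constant, so these are also homothety classes.
\end{proof}

\end{document}
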